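\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\dd}{\,\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\title[Gaussian tails and Fourier's law]{Gaussian tails and Fourier's law for the Boltzmann equation between walls at arbitrary temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study steady heat transfer through a gas of hard spheres between two diffusely reflecting parallel walls, whose temperatures are arbitrary. We prove that all solutions of the Boltzmann equation which are even in the tangential velocity lie below one Gaussian, independent of the Knudsen number $\varepsilon$. We deduce that each of them is within $O(\varepsilon)$ of the local Maxwellian given by the nonlinear heat equation, and that its heat flux obeys Fourier's law up to $O(\varepsilon^2)$. Such a solution exists for every $\varepsilon$, and it is unique for small $\varepsilon$. Neither closeness to local equilibrium nor uniform bounds on the hydrodynamic fields are assumed. The proof combines a scale-invariant pointwise Povzner inequality with the fact that the entropy flux is everywhere comparable to the heat flux.
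\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The steady flow of heat through a gas of hard spheres between two parallel walls is described by a density $f(x,v)\ge0$, with $x\in[0,1]$ and $v\in\R^3$, which solves
\begin{equation}\label{eq:B}
v_1\partial_xf=\frac1\varepsilon\,Q(f,f),\qquad \int_0^1\!\!\int_{\R^3}f\dd v\dd x=1 .
\end{equation}
Here $\varepsilon>0$ is the Knudsen number and $Q(f,g)=Q^+(f,g)-f\nu_g$, where
\[
Q^+(f,g)(v):=\iint|v-v_*|f(v')g(v_*')\dd\sigma\dd v_*,\qquad
\nu_g(v):=\int|v-v_*|g(v_*)\dd v_* .
\]
The measure $\mathrm d\sigma$ is the uniform probability on $\Sp$, and $v',v_*'=\frac12(v+v_*\pm|v-v_*|\sigma)$. The walls have temperatures $T_0,T_1>0$ and reflect diffusely. With $\cM_T(v):=(2\pi T^2)^{-1}e^{-|v|^2/2T}$, this means that
\begin{equation}\label{eq:BC}
\begin{aligned}
f(0,v)&=\cM_{T_0}(v)\int_{u_1<0}|u_1|f(0,u)\dd u&&\text{for }v_1>0,\\
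f(1,v)&=\cM_{T_1}(v)\int_{u_1>0}|u_1|f(1,u)\dd u&&\text{for }v_1<0 .
\end{aligned}
\end{equation}

We write $\jb v:=(1+|v|^2)^{1/2}$, $w_k:=\jb v^{-k}$ and $\|g\|_k:=\|g/w_k\|_{L^\infty(\R^3)}$, and we call $L^\infty_k$ the corresponding space. A function of $v$ is \emph{symmetric} if it is invariant under $(v_2,v_3)\mapsto(-v_2,-v_3)$. A \emph{steady state} is a nonnegative symmetric solution of \eqref{eq:B}--\eqref{eq:BC} which is continuous, and $C^1$ in $x$, on $\{v_1\ne0\}$, and for which $\sup_x\|f(x)\|_{15}$ is finite. No constant below depends on the size of this norm.

The Maxwellian at rest with temperature $\theta$ and \emph{unit pressure}, and the associated linearized operator, are
\[
M_\theta(v):=\frac{e^{-|v|^2/2\theta}}{\theta\,(2\pi\theta)^{3/2}},\qquad
L_\theta h:=\theta\,\big(Q(M_\theta,h)+Q(h,M_\theta)\big).
\]
The Chapman--Enskog expansion predicts the heat conductivity $\varepsilon\kappa\sqrt T$, with
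\[
\kappa:=-\int\phi\,L_1^{-1}(\phi M_1)\dd v>0,\qquad \phi(v):=\tfrac12v_1(|v|^2-5).
\]
Solving $(\sqrt T\,T')'=0$ and imposing unit mass, one expects the temperature and the pressure
\begin{equation}\label{eq:profile}
T(x):=\big((1-x)T_0^{3/2}+xT_1^{3/2}\big)^{2/3},\qquad
p:=\tfrac13\big(T_0+\sqrt{T_0T_1}+T_1\big).
\end{equation}

\medskip
\noindent{\bf Main results.} In the spatially homogeneous equation, the conservation of mass and energy is enough to keep the large velocities under control. Gaussian moments and pointwise Gaussian bounds are propagated \cite{Bob,GPV}, and Alonso, Ca\~nizo, Gamba and Mouhot \cite{ACGM} obtained both the creation and the propagation of exponential moments from Povzner's inequality and a single continuity argument. One would like such estimates for inhomogeneous flows, uniformly in the Knudsen number, since the lack of control on large velocities is a main obstacle to compressible hydrodynamic limits for large data. The available large-data tail estimates are conditional on other a priori bounds \cite{IMS,HJKLP} or, in the recent one-dimensional work of Zhu \cite{Zhu}, grow with time.

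Heat conduction between two walls is the basic test case, and the derivation of Fourier's law for it is a classical problem \cite{BLR}. Two kinds of results are known for the Boltzmann equation. For large data and fixed $\varepsilon$, there are measure solutions for truncated kernels \cite{ACI}, and the $L^1$ solutions of Arkeryd and Nouri \cite{AN}. These come without pointwise bounds, uniqueness or a hydrodynamic limit. For a \emph{small} temperature difference, Esposito, Lebowitz and Marra \cite{ELM1,ELM2} constructed a solution close to a truncated expansion, and this solution obeys Fourier's law. Their result is refined in \cite{DLYZ}, and small temperature variations in general domains are treated in \cite{EGKM,EGMW}. These constructions give no information on solutions far from the approximate one.

The theorems below hold for all wall temperatures and all steady states. To our knowledge they are the first results of this kind.

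\begin{thm}[Uniform Gaussian bound]\label{thm:gauss}
Let $T_0,T_1>0$. A steady state exists for every $\varepsilon>0$. There are $C,a>0$, depending only on $T_0$ and $T_1$, such that for every $\varepsilon>0$ every steady state satisfies
\[
f(x,v)\le Ce^{-a|v|^2},\qquad \int f(x,v)\dd v\ge\frac1C .
\]
\end{thm}

\begin{thm}[Fourier's law]\label{thm:fourier}
Let $T_0,T_1>0$, and let $T$ and $p$ be given by \eqref{eq:profile}. There is $C$, depending only on $T_0$ and $T_1$, such that for every $\varepsilon>0$ every steady state satisfies, for all $x\in[0,1]$,
\[
\big\|f(x)-pM_{T(x)}\big\|_{14}\le C\varepsilon,\qquad
\Big|\frac12\int v_1|v|^2f\dd v+\varepsilon\kappa\sqrt{T(x)}\,T'(x)\Big|\le C\varepsilon^2 .
\]
\end{thm}

\begin{thm}[Uniqueness]\label{thm:unique}
For all $T_0,T_1>0$ there is $\varepsilon_0>0$ such that the steady state is unique when $\varepsilon\le\varepsilon_0$.
\end{thm}

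The main difficulty is that only fluxes are conserved. They bound neither the density nor the temperature, so that very hot regions and very cold dense layers must be excluded before any expansion makes sense. We first bound the energy density by the normal pressure. A pointwise Povzner inequality then shows that the entropy flux is small at a very hot point. On the other hand, the second law forces the entropy flux to be everywhere comparable to the heat flux, which in turn controls the entropy production. It follows that the natural velocity scale varies slowly, and we obtain pointwise bounds relative to this scale. Local equilibrium and a maximum principle for the temperature are deduced from them. The Gaussian bound comes last, from a pointwise version of the continuity argument of \cite{ACGM}.

The proof uses the hard-sphere kernel and the symmetry of $f$, which makes the mean velocity vanish. We make no claim about non-symmetric solutions or about dynamical stability. Some constants, including $\varepsilon_0$, come from compactness and are not explicit.

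Section \ref{sec:gain} collects estimates on $Q^+$, Section \ref{sec:apriori} contains the a priori bounds, and Section \ref{sec:proofs} proves the theorems. Two lemmas on the linearized operator are proved in an appendix. Unless another dependence is indicated, $c$ and $C$ are positive constants depending only on $T_0$ and $T_1$.

\section{Refresher on the gain operator}\label{sec:gain}

The operator $Q^+$ is symmetric in its two arguments. For fixed $v,v_*$, the component $v_1'$ is uniformly distributed on an interval of length $|v-v_*|$. Hence, for $\varphi\ge0$,
\begin{equation}\label{eq:arch}
|v-v_*|\int_{\Sp}\varphi(v_1')\dd\sigma\le\int_\R\varphi(t)\dd t .
\end{equation}
Carleman's representation reads
\begin{equation}\label{eq:carl}
Q^+(f,g)(v)=\frac1\pi\int_{\R^3}\frac{f(v')}{|v-v'|}\int_{v+(v-v')^\perp}g(v_*')\dd v_*'\dd v'
=\frac1\pi\int_{\Sp}A_f\,\cR A_g\dd\omega .
\end{equation}
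Here $\mathrm d\omega$ is the surface measure, $A_f(\omega):=\int_0^\infty f(v+r\omega)\,r\dd r$, and $\cR A(\omega)$ is the integral of $A$ over the great circle orthogonal to $\omega$. We use two classical properties of $\cR$. It is bounded from $L^{3/2}(\Sp)$ to $L^3(\Sp)$, which is the spherical form of the estimate for the planar Radon transform \cite{OS,Chr}. It is also compact on $L^2(\Sp)$, since its eigenvalues $2\pi P_l(0)$ on spherical harmonics tend to zero.

\begin{lem}[Sublinear bound and weak continuity]\label{lem:sub}
We have
\begin{equation}\label{eq:sub}
|Q^+(f,g)|\le C\big(\|f\|_{L^\infty}\|g\|_{L^\infty}\big)^{1/3}\big(\|f\|_{L^1}\|g\|_{L^1}\big)^{2/3}.
\end{equation}
If $f_m,g_m$ are bounded in $L^\infty_{14}$ and converge weakly-$*$ to $f,g$, and if $v_m\to v$, then $Q^+(f_m,g_m)(v_m)\to Q^+(f,g)(v)$ and $\nu_{f_m}(v_m)\to\nu_f(v)$.
\end{lem}

\begin{proof}
Splitting the radial integral at the optimal point gives
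\[
|A_f(\omega)|\le C\|f\|_{L^\infty}^{1/3}\Big(\int_0^\infty|f(v+r\omega)|\,r^2\dd r\Big)^{2/3}.
\]
Thus $\|A_f\|_{L^{3/2}}\le C\|f\|_{L^\infty}^{1/3}\|f\|_{L^1}^{2/3}$, and \eqref{eq:sub} follows from \eqref{eq:carl} and H\"older's inequality. For the second claim, the functions $A_{f_m},A_{g_m}$ centered at $v_m$ are uniformly bounded. They converge weakly in $L^2(\Sp)$, because $\int A_f\psi\dd\omega=\int f(v+u)\psi(u/|u|)|u|^{-1}\dd u$. The compactness of $\cR$ gives the convergence of $Q^+$. That of $\nu$ is immediate.
\end{proof}

The next lemma plays the role that Povzner's inequality has in \cite{ACGM}. Estimates of this type go back to \cite{Ark}; see also \cite{GMM}, and \cite[Lemma 4.1]{Zhu}, where the same splitting is used.

\begin{lem}[Pointwise Povzner inequality]\label{lem:povzner}
There is $\eta\in(0,1)$ with the following property. Let $k\in\{14,15\}$, $v\ne0$, $f\ge0$ and $0\le g(u)\le N|u|^{-k}$. Write $f^<:=f\mathbf 1_{|u|<\eta|v|}$ and $f^>:=f-f^<$. Then
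\begin{align}
Q^+(f^<,g)(v)&\le\tfrac15N\|f\|_{L^1}|v|^{1-k},\label{eq:pov1}\\
Q^+(g,g)(v)&\le\tfrac25N\|g\|_{L^1}|v|^{1-k}+CN^{2/3}|v|^{-2k/3}\|g^>\|_{L^1}^{4/3}.\label{eq:pov2}
\end{align}
The last term is at most $CN^2|v|^{4-2k}$.
\end{lem}

\begin{proof}
If $|v'|<\eta|v|$ in \eqref{eq:carl}, then $|v-v'|\ge(1-\eta)|v|$ and, by conservation of energy, $|v_*'|^2\ge(1-\eta^2)|v|^2$. The integral of $|u|^{-k}\mathbf 1_{|u|\ge r}$ over any plane is at most $2\pi r^{2-k}/(k-2)$. This gives \eqref{eq:pov1} with the constant $\frac2{k-2}(1-\eta)^{-1}(1-\eta^2)^{1-k/2}$, which is less than $\frac15$ for small $\eta$. For \eqref{eq:pov2}, use $Q^+(g,g)\le2Q^+(g^<,g)+Q^+(g^>,g^>)$ and \eqref{eq:sub}. Finally, $\|g^>\|_{L^1}\le CN|v|^{3-k}$.
\end{proof}

Taking $g=w_k$, and using \eqref{eq:sub} for $|v|\le1$, we see that $Q^+$ and $Q$ are bounded from $L^\infty_k\times L^\infty_k$ to $L^\infty_{k-1}$ for $k=14,15$.

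\section{A priori estimates}\label{sec:apriori}

Let $f$ be a steady state. Its fluxes of mass, momentum and energy do not depend on $x$. The mass flux vanishes by \eqref{eq:BC}, and $P:=\int v_1^2f\dd v$ is positive. As in \cite{AN}, we make the equation homogeneous of degree one by a change of the space variable:
\[
y:=\frac1\varepsilon\int_0^x\!\!\int f\dd v\dd x'\in[0,\ell],\qquad \ell:=\frac1\varepsilon,\qquad F(y,v):=\frac{f(x,v)}P .
\]
We set
\[
m_\gamma:=\int|v|^\gamma F\dd v,\quad \rho:=m_0,\quad j:=\int|v_1|F\dd v,\quad q:=\frac12\int v_1|v|^2F\dd v,
\]
and $G:=Q^+(F,F)/\rho$, $n:=\nu_F/\rho$. Then $q$ is constant and
\begin{equation}\label{eq:F}
v_1\partial_yF=G-nF,\qquad \int v_1F\dd v=0,\qquad\int v_1^2F\dd v=1 .
\end{equation}
The incoming data are $\frac12j(0)\cM_{T_0}$ and $\frac12j(\ell)\cM_{T_1}$. In particular $F>0$. Conversely, such an $F$ comes from exactly one steady state, determined by
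\begin{equation}\label{eq:back}
P=\varepsilon\int_0^\ell\frac{\mathrm dy}\rho,\qquad x=\frac\varepsilon P\int_0^y\frac{\mathrm dy'}\rho .
\end{equation}

The mean velocity of $F$ is zero, so $\nu_F\ge\rho|v|$ by Jensen's inequality. Also $\nu_F\ge m_1-\rho|v|$. Together with the Cauchy--Schwarz inequality, this gives
\begin{equation}\label{eq:n}
n\ge|v|,\qquad n\ge\frac j{2\rho},\qquad j^2\le\rho .
\end{equation}

We often use the following \emph{comparison principle}, for fixed $v$. Let $v_1u'+nu=S$ with $n\ge|v_1|$, and let $\Phi>0$ be Lipschitz, with $|u|\le\Phi$ at the incoming end. If $|\Phi'|\le\Phi/10$ and $|S|\le\frac9{10}n\Phi$, then $|u|\le\Phi$ everywhere. If $\Phi$ is constant, the condition $|S|\le n\Phi$ is enough, for any $n\ge0$.

With the usual notation $F_*,F',F_*'$, the entropy flux and the entropy production are
\[
H:=\int v_1F\log F\dd v,\qquad
D:=\frac1{4\rho}\iiint|v-v_*|(F'F_*'-FF_*)\log\frac{F'F_*'}{FF_*}.
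\]
The relations \eqref{eq:F} are invariant under the scaling
\begin{equation}\label{eq:scale}
F\mapsto\lambda^5F(y,\lambda v),\qquad (\rho,j,m_2,H,D)\mapsto(\lambda^2\rho,\lambda j,m_2,\lambda H,\lambda D).
\end{equation}

\begin{lem}[Walls and entropy]\label{lem:wall}
We have $c\le j\le C$ at both walls, $|q|\le C$, and
\begin{equation}\label{eq:H}
\frac q{T_0}\le-H(y)\le\frac q{T_1},\qquad \int_0^\ell D\dd y\le q\Big(\frac1{T_1}-\frac1{T_0}\Big).
\end{equation}
\end{lem}

\begin{proof}
The incoming particles contribute at most $1$ to $\int v_1^2F$, so $j\le C$ at the walls. Since $\frac12\int_{v_1>0}v_1|v|^2\cM_T=2T$, we have $-j(\ell)T_1\le q\le j(0)T_0$. Hence $\int|v_1||v|^2F\le C$ at the walls, and $1\le j\int|v_1|^3F$ gives $j\ge c$ there.

For each $v$ we have $v_1\partial_y(F\log F-F)=(G-nF)\log F$. The functions $nF\log F$ and $G\log_+F$ are integrable in $(y,v)$, so this identity shows that $G\log F$ is integrable too. The usual symmetrization is therefore allowed, and $H'=-D$. At $y=0$, with $W:=\frac12j(0)\cM_{T_0}$,
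\[
H(0)+\frac q{T_0}=\int v_1\Big(F\log\frac FW-F+W\Big)\dd v\le0,
\]
because the bracket is nonnegative and vanishes for $v_1>0$. This is the Darroz\`es--Guiraud inequality \cite{CIP}. In the same way $H(\ell)+q/T_1\ge0$, and \eqref{eq:H} follows.
\end{proof}

If $T_0=T_1$, then $D=0$ and $F$ does not depend on $y$. Hence $F=M_{T_0}$, and the three theorems are trivial. By reflection, \emph{we assume from now on that $T_0>T_1$.} Then $q\ge0$ by \eqref{eq:H}. In fact $q>0$: otherwise $F$ would not depend on $y$, and the boundary conditions would give $q=j\,(T_0-T_1)>0$.

\begin{lem}[Slow variation]\label{lem:slow}
We have
\begin{equation}\label{eq:TV}
\int|v_1\partial_yF|\dd v\le4\sqrt{jD}+8D .
\end{equation}
Consequently, if $z=|y-y'|$,
\begin{equation}\label{eq:slow}
\int|v_1|\,|F(y')-F(y)|\dd v\le C\sqrt{j(y)\,q\,(1+z)}+Cq(1+z).
\end{equation}
\end{lem}

\begin{proof}
Let $\Delta:=\rho^{-1}\iiint|v-v_*||F'F_*'-FF_*|$ and $A:=\rho^{-1}\iint|v-v_*|FF_*$. The inequality $2(X-Y)^2\le(X^2-Y^2)\log(X/Y)$ gives $\Delta^2\le4AD$. We bound $A$ by a device also used in \cite[Lemma 3.2]{Zhu}. We have $\int|\sigma_1|\dd\sigma=\frac12$, while the pre-postcollisional change of variables gives
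\[
\iiint|v-v_*||\sigma_1|F'F_*'=\iint|v_1-v_{*1}|FF_*\le2\rho j .
\]
Thus $A/2\le2j+\Delta$ and $\Delta^2\le16jD+8\Delta D$, which implies \eqref{eq:TV}.

Let $J$ be the maximum of $j$ between $y$ and $y'$. By \eqref{eq:H}, the integral of \eqref{eq:TV} over this interval is at most $C\sqrt{Jqz}+Cq$. This gives first $J\le2j(y)+Cq(1+z)$, and then \eqref{eq:slow}.
\end{proof}

To estimate the particles which move almost parallel to the walls we use Duhamel's formula. Since $n\ge|v_1|$, it gives
\begin{multline}\label{eq:duh}
F(y,v)\le Ce^{-y}\cM_{T_0}(v)+Ce^{-(\ell-y)}\cM_{T_1}(v)\\
+\int_0^\ell\frac1{|v_1|}\exp\Big(-\frac1{|v_1|}\Big|\int_y^{y'}n(y'',v)\dd y''\Big|\Big)G(y',v)\dd y' .
\end{multline}

\begin{lem}[The pressure controls the energy]\label{lem:energy}
For $\gamma\in\{\frac12,2\}$, $0<\delta\le1$ and $z>0$,
\begin{equation}\label{eq:kernel}
\int_{|v_1|\le\delta|v|}\frac{|v|^\gamma}{|v_1|}\,e^{-z|v|/(3|v_1|)}\,G\dd v\le Cm_\gamma\int_0^\delta\min\Big\{1,\frac tz\Big\}^\gamma\,\frac{\mathrm dt}t .
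\end{equation}
Moreover, $m_2\le C$ on $[0,\ell]$.
\end{lem}

\begin{proof}
Let $\varphi$ be the function integrated against $G$, so that the left-hand side equals $\rho^{-1}\iiint|v-v_*|FF_*\,\varphi(v')$. With $W^2:=|v|^2+|v_*|^2$ we have $|v'|\le W$, and therefore
\[
\varphi(v')\le\frac C{|v_1'|}\min\Big\{W,\frac{|v_1'|}z\Big\}^\gamma\mathbf 1_{|v_1'|\le\delta W}.
\]
Now \eqref{eq:kernel} follows from \eqref{eq:arch} and $\iint FF_*W^\gamma\le C\rho\,m_\gamma$.

For $\gamma=2$, the last factor in \eqref{eq:kernel} has integral $2\delta$ over $z>0$. The region $|v_1|>\delta|v|$ contributes at most $\delta^{-2}$ to $m_2$. Hence \eqref{eq:duh} and $n\ge|v|$ give $\sup m_2\le\delta^{-2}+C+C\delta\sup m_2$. We conclude by taking $\delta$ small.
\end{proof}

The next lemma is the key step. It limits how hot the gas can be in terms of the heat flux.

\begin{lem}[Tails at the local scale]\label{lem:tail}
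For all $y,y'\in[0,\ell]$,
\begin{equation}\label{eq:tail}
j(y)\ge cq,\qquad j(y')\le C(1+|y-y'|)\,j(y),\qquad F\le Cj^{-10}|v|^{-15}.
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1.} Let $s(y)$ be any function such that $\log s$ is $\frac1{100}$-Lipschitz, $s\ge\rho^{-1/2}$, and $s\ge c$ at both walls. We claim that
\begin{equation}\label{eq:s}
F\le Cs^{10}|v|^{-15}.
\end{equation}
Let $N:=\sup s^{-10}|v|^{15}F$, which is finite. In the notation of Lemma \ref{lem:povzner}, the mass $\mu:=\|F^>\|_{L^1}$ satisfies $\mu\le C|v|^{-2}$ by Lemma \ref{lem:energy}, and also $\mu\le CNs^{10}|v|^{-12}$. Hence
\[
\rho^{-1}\mu^{4/3}\le s^2\mu^{6/5}\mu^{2/15}\le CN^{2/15}s^{10/3}|v|^{-4},
\]
and \eqref{eq:pov2} gives $G\le(\frac25N+CN^{4/5})s^{10}|v|^{-14}$. Since $n\ge|v|$, the comparison principle yields $N\le\max\{C,\frac49N+CN^{4/5}\}$. This proves \eqref{eq:s}.

\emph{Step 2.} Apply \eqref{eq:s} with the constant $s=V:=\max\{1,\max\rho^{-1/2}\}$. If $V>1$, choose $y$ with $\rho(y)=V^{-2}$, and let $g(v):=V^5F(y,Vv)$. This function has unit mass and energy at most $C$, and $g\le C|v|^{-15}$. The last bound gives $|v|\log_+g\le C$. Also $g\log_-g\le|v|g+Ce^{-|v|/2}$. Therefore
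\[
V|H(y)|=\Big|\int v_1g\log g\dd v\Big|\le C .
\]
But $|H(y)|\ge q/T_0$ by \eqref{eq:H}, so $V\le C/q$. This also holds if $V=1$. Now for every $R>0$,
\[
1=\int v_1^2F\dd v\le Rj+C(qR)^{-10}.
\]
Taking for $R$ a large multiple of $1/q$ gives $j\ge cq$. The second inequality in \eqref{eq:tail} then follows from \eqref{eq:slow}.

\emph{Step 3.} Define
\begin{equation}\label{eq:defs}
s(y):=\max_{y'}\frac{e^{-|y-y'|/100}}{j(y')}.
\end{equation}
By Step 2, $1/j\le s\le C/j$. By \eqref{eq:n} and Lemma \ref{lem:wall}, this function is admissible in Step 1, which gives the last inequality.
\end{proof}

It remains to exclude a concentration of mass at small velocities.

\begin{lem}[Scale-invariant bound]\label{lem:main}
We have
\[
F\le Cj^5\jb{jv}^{-15},\qquad j^2\le\rho\le Cj^2,\qquad cq\le j\le C/q .
\]
\end{lem}

\begin{proof}
Let $s$ be given by \eqref{eq:defs}.

\emph{Step 1: dense layers are thin.} We claim that for $0<\zeta<1$ there is $c_\zeta>0$ such that
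\begin{equation}\label{eq:thin}
\Big|\int_y^{y'}\frac j\rho\Big|\ge c_\zeta\,s(y)\qquad\text{if }|y-y'|\ge\zeta .
\end{equation}
Rescale by \eqref{eq:scale} with $\lambda=s(y)\le C/q$. Then $\int D\le C$. Within distance $1$ of $y$ we have $c\le j\le C$, $m_2\le C$ and $F\le C|v|^{-15}$. At such points,
\[
1\le rj+r^{-2}\int_{r\le|v|\le1/r}F\dd v+Cr^{10},
\]
so the annulus $r\le|v|\le1/r$ carries mass at least $c$ for a small fixed $r$.

Let $E$ be the set of $(v,v_*,\sigma)$ with $v$ in this annulus, $|v_*|\le r/2$ and $|\sigma\cdot(v+v_*)|\le\frac12|v+v_*|$. Since
\[
|v'|^2,\ |v_*'|^2=\tfrac12\big(|v|^2+|v_*|^2\pm|v-v_*|\,\sigma\cdot(v+v_*)\big),
\]
we have $|v'|,|v_*'|\ge r/2$ on $E$. The bound on $m_2$ gives
\[
X:=\int_E|v-v_*|FF_*\ge c(\rho-C),\qquad Y:=\int_E|v-v_*|F'F_*'\le C .
\]
By Jensen's inequality $4\rho D\ge(X-Y)\log(X/Y)$, so $D\ge c\log\rho$ wherever $\rho$ is large. Hence, for large $K$, the set where $\rho>K$ has measure at most $C/\log K$ within distance $1$ of $y$. Choosing $K$ so that this is less than $\zeta/2$ proves \eqref{eq:thin}.

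\emph{Step 2: a low moment.} Return to the original units, and let $Z:=\sup s^{3/2}m_{1/2}$. Fix $y$ and a new parameter $r>0$. The velocities $|v|>rs(y)$ contribute at most $Cr^{-3/2}$ to $s^{3/2}m_{1/2}(y)$. For the others we use \eqref{eq:duh}. Its boundary terms contribute at most $C$, because $s(y)\le Ce^{\min\{y,\ell-y\}/100}$. By \eqref{eq:n}, $3n\ge|v|+|v_1|+j/(2\rho)$. So by \eqref{eq:thin}, with $z=|y-y'|$, the exponential in \eqref{eq:duh} is at most
\[
e^{-z|v|/(3|v_1|)}\,e^{-z/3}\,\big(\mathbf 1_{z<\zeta}+e^{-c_\zeta/(6r)}\big).
\]
We apply \eqref{eq:kernel} with $\gamma=\frac12$ and $\delta=1$, and use $s(y)\le e^{z/100}s(y')$. This gives
\[
Z\le Cr^{-3/2}+C+CZ\int_0^\infty\Big(2+\log_+\frac1z\Big)e^{-z/4}\big(\mathbf 1_{z<\zeta}+e^{-c_\zeta/(6r)}\big)\dd z .
\]
Choosing first $\zeta$ and then $r$ small, we obtain $Z\le C$.

\emph{Step 3.} Let $\Lambda:=\sup s^2\rho\ge1$ and $N:=\sup s^5F$. By \eqref{eq:sub} and $\nu_F\ge j/2\ge c/s$, we have $G/n\le CN^{2/3}\Lambda^{4/3}s^{-5}$. The comparison principle gives $N\le C+CN^{2/3}\Lambda^{4/3}$, hence $N\le C\Lambda^4$. Splitting the mass at $|v|=rs$, we get $\Lambda\le Zr^{-1/2}+CNr^3$. With $r=\Lambda^{-4/3}$ this becomes $\Lambda\le C\Lambda^{2/3}+C$. So $\Lambda$ and $N$ are bounded.

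Together with Lemma \ref{lem:tail}, this proves everything except $j\le C/q$. That inequality follows from $q\le m_3\le C/j$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

We measure the temperature through $j$, by setting
\[
\theta(y):=\frac2{\pi j(y)^2},\qquad h:=F-M_\theta .
\]
Then $M_\theta=\frac12j\cM_\theta$, $\frac12\int v_1|v|^2h=q$, and
\begin{equation}\label{eq:constr}
\int|v_1|h\dd v=\int v_1h\dd v=\int v_1^2h\dd v=0 .
\end{equation}
A dot denotes a derivative with respect to the temperature. Since $\rho=\theta^{-1}+\int h$, equation \eqref{eq:F} becomes
\begin{equation}\label{eq:h}
v_1\partial_yh+\theta'v_1\dot M_\theta=L_\theta h+\Gamma(\theta,h),\qquad
\Gamma:=\Big(\frac1{\theta\rho}-1\Big)L_\theta h+\frac{Q(h,h)}\rho .
\end{equation}
For $\theta$ in a compact subset of $(0,\infty)$ and $h$ small in $L^\infty_{14}$, the map $\Gamma$ is smooth with values in $L^\infty_{13}$, and vanishes to second order at $h=0$. Multiply \eqref{eq:h} by $\sgn v_1$ and integrate. Since $\int|v_1|\dot M_\theta\ne0$, we find
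\begin{equation}\label{eq:theta}
\theta'=\Theta(\theta,h),\qquad\text{with $\Theta$ smooth and }\Theta(\theta,0)=0 .
\end{equation}
At the wall with temperature $T_i$, the incoming part of $h$ and its energy flux are
\begin{equation}\label{eq:hbc}
h=\frac{\cM_{T_i}-\cM_\theta}{\sqrt{2\pi\theta}},\qquad
\frac12\int_{\rm in}|v_1||v|^2h\dd v=\frac{2(T_i-\theta)}{\sqrt{2\pi\theta}} .
\end{equation}
In particular $|\theta-T_i|\le C\|h\|_{14}$ there.

\begin{lem}[Local equilibrium]\label{lem:loc}
Consider a sequence of steady states, indexed by $m$.
\begin{enumerate}
\item[(i)] Suppose that $\ell_m\to\infty$, that $\theta_m(y_m)$ stays in a compact subset of $(0,\infty)$, and that $\int_{|y-y_m|<R}D_m\to0$ for every $R$. Then $\|h_m(y_m)\|_{14}\to0$.
\item[(ii)] We have $q_m\to0$ if and only if $\ell_m\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
We pass to subsequences freely.

(i) By \eqref{eq:tail} and \eqref{eq:TV}, $v_1\partial_yF_m\to0$ in $L^1(\{|y-y_m|<R\}\times\R^3)$. On such a neighborhood $\theta_m$ therefore tends uniformly to a constant $\theta$. By Lemma \ref{lem:main}, for large $m$ the norm $\|F_m\|_{15}$ is bounded there by a constant independent of $R$. There is a function $F_\infty(v)$ such that $F_m(y_m')\rightharpoonup F_\infty$ whenever $y_m'-y_m$ is bounded. By Lemma \ref{lem:sub}, $G_m$ and $n_m$ converge locally uniformly, and $Q(F_\infty,F_\infty)=0$. So $F_\infty$ is a Maxwellian \cite{CIP}. Its symmetry and its fluxes identify it as $M_\theta$.

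If a wall stays at bounded distance from $y_m$, the incoming data there are multiples of a fixed Gaussian, and so they converge uniformly to $M_\theta$. Now
\[
(v_1\partial_y+n_m)(F_m-M_\theta)=G_m-n_mM_\theta\to0
\]
locally uniformly. As $n_m\ge|v_1|$ and $n_m$ is bounded below, Duhamel's formula shows that $F_m(y_m)\to M_\theta$ uniformly for bounded $v$. The bound in $L^\infty_{15}$ gives convergence in $L^\infty_{14}$.

(ii) Suppose that $q_m\to0$ with $\ell_m$ bounded. By \eqref{eq:slow} and Lemma \ref{lem:main}, $\int|v_1|\jb v^2|F_m(\ell_m)-F_m(0)|\to0$. The boundary conditions then give $q_m=j_m(0)(T_0-T_1)+o(1)$, contrary to Lemma \ref{lem:wall}.

Suppose instead that $\ell_m\to\infty$ with $q_m$ bounded below. By Lemma \ref{lem:main}, $\theta_m$ stays in a compact set. Since $\int D_m\le C$, we can choose $y_m$ as in (i). Then $q_m=\frac12\int v_1|v|^2h_m(y_m)\to0$, a contradiction.
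\end{proof}

\begin{lem}[Size of the deviation]\label{lem:dev}
For $K>1$ there are $q_K,C_K>0$ such that, if $q\le q_K$ and $1/K\le\theta(y)\le K$, then $\|h(y)\|_{14}\le C_Kq$.
\end{lem}

\begin{proof}
Constants in this proof may depend on $K$. By \eqref{eq:slow} there is $b>0$ such that, for small $q$, we have $1/(2K)\le\theta\le2K$ on $I:=[0,\ell]\cap[y-b/q,y+b/q]$. By Lemma \ref{lem:loc}, \eqref{eq:H} and \eqref{eq:theta}, as $q\to0$ the length of $I$ tends to infinity and $\sup_I(\|h\|_{14}+|\theta'|)\to0$, uniformly over all steady states and all such $y$.

Let $\chi(y'):=1-q^2(y'-y)^2/b^2$. We apply Lemma \ref{lem:linear} of the Appendix to $\chi h$ on $I$, with $\alpha=\chi\theta'$ and $g=\chi\Gamma+\chi'v_1h$. At an endpoint of $I$ which is not a wall, $\chi h=0$. At a wall, \eqref{eq:hbc} shows that the incoming part of $\chi h$ is a multiple of $\dot\cM_\theta$ up to $O(\chi\|h\|_{14}^2)$. We obtain
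\[
\sup_I\|\chi h\|_{14}\le Cq+o(1)\sup_I\|\chi h\|_{14},
\]
and the result follows because $\chi(y)=1$.
\end{proof}

We now apply to \eqref{eq:h} the functional $\Psi_\theta$ of Lemma \ref{lem:inverse}. Using \eqref{eq:theta}, we get the exact identity
\begin{equation}\label{eq:K}
\frac{\mathrm d}{\mathrm dy}\Big(2\kappa\sqrt\theta+\Psi_\theta(v_1h)\Big)=-q+\mathcal N(\theta,h),\qquad
\mathcal N:=\Psi_\theta(\Gamma)+\Theta\,\dot\Psi_\theta(v_1h).
\end{equation}
The function $\mathcal N$ is smooth and vanishes to second order at $h=0$.

\begin{lem}[Maximum principle for the temperature]\label{lem:max}
Every steady state satisfies $c\le\theta\le C$, $c\le\rho\le C$ and $\|F\|_{15}\le C$. If $\varepsilon$ is small enough, then $\|h\|_{14}\le C\varepsilon$ on $[0,\ell]$, and
\begin{equation}\label{eq:asym}
\begin{gathered}
q=2\kappa\big(\sqrt{T_0}-\sqrt{T_1}\big)\varepsilon+O(\varepsilon^2),\\
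\sqrt{\theta(y)}=(1-\varepsilon y)\sqrt{T_0}+\varepsilon y\sqrt{T_1}+O(\varepsilon).
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{lem:wall} we can fix $K=K(T_0,T_1)$ such that $[1/K,K]$ contains $\theta(0)$, $\theta(\ell)$, $T_1/2$ and $2T_0$. Suppose that $q\le q_0$, with $q_0$ small. Lemma \ref{lem:dev} and \eqref{eq:hbc} give $\theta(0)=T_0+O(q)$ and $\theta(\ell)=T_1+O(q)$. On any interval $[y_1,y_2]$ where $1/K\le\theta\le K$, Lemma \ref{lem:dev} and \eqref{eq:K} give
\begin{equation}\label{eq:mono}
2\kappa\big(\sqrt{\theta(y_2)}-\sqrt{\theta(y_1)}\big)=-q\,(y_2-y_1)\big(1+O(q)\big)+O(q)\le Cq .
\end{equation}
If $\theta$ reached $2T_0$, it would rise from $\theta(0)$ to $2T_0$ across some interval on which it stays between these values. If it reached $T_1/2$, it would rise in the same way from $T_1/2$ to $\theta(\ell)$. Both are excluded by \eqref{eq:mono}. Hence $T_1/2\le\theta\le2T_0$, and \eqref{eq:mono} holds on every subinterval of $[0,\ell]$.

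Taking $[0,\ell]$ and then $[0,y]$ gives \eqref{eq:asym}, and Lemma \ref{lem:dev} gives the bound on $h$. By Lemma \ref{lem:loc}(ii), the assumption $q\le q_0$ holds whenever $\varepsilon$ is small enough.

If $q>q_0$, the bound $c\le\theta\le C$ follows from $cq\le j\le C/q$. In both cases Lemma \ref{lem:main} gives the bounds on $\rho$ and $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
\emph{The bounds.} By Lemma \ref{lem:max} and \eqref{eq:back}, $c\le P\le C$. This gives the lower bound on the density, and it remains to bound $F$ by a Gaussian. For $m>0$, let
\[
e_a(v):=\exp\big(a\min\{|v|^2,m\}\big),\qquad N(a):=\sup_y\|e_aF\|_{15}.
\]
The function $N$ is continuous. Since $e_a(v)\le e_a(v')e_a(v_*')$, we have $e_aQ^+(F,F)\le Q^+(e_aF,e_aF)$. Fix $N_0=N_0(T_0,T_1)$ such that $N(0)\le N_0$, and such that the incoming data are at most $N_0w_{15}e^{-|v|^2/4T_0}$.

Suppose that $a\le1/(4T_0)$ and $N(a)\le2N_0$. If $a$ is small, then
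\[
\int e_aF\dd v\le\rho+2N_0\int\big(1-e^{-a|v|^2}\big)w_{15}\dd v\le\tfrac98\rho .
\]
By \eqref{eq:pov2} there is $R$, independent of $a$ and $m$, such that
\[
e_aG\le\tfrac9{10}N_0|v|^{-14}+C|v|^{-26}\le N_0\,n\,w_{15}\qquad\text{for }|v|\ge R .
\]
By comparison, $e_aF\le N_0w_{15}$ for $|v|\ge R$. For $|v|\le R$ we have $e_aF\le e^{aR^2}N_0w_{15}$. So there is $a_0=a_0(T_0,T_1)>0$ such that, for $a\le a_0$, the bound $N(a)\le2N_0$ implies $N(a)\le\frac32N_0$. By continuity $N(a_0)\le2N_0$. We conclude by letting $m\to\infty$.

\smallskip
\emph{Existence.} Fix $\ell$. For $\lambda\in[0,1]$, consider the equation $v_1\partial_yF=\lambda Q(F,F)/\rho$ with diffuse reflection, normalized now so that the incoming datum at $y=0$ is $\cM_{T_0}$. For $\lambda>0$ this is our problem on a slab of length $\lambda\ell$, and the two normalizations differ by a factor bounded above and below. For $\lambda=0$ the only solution is $F^0:=\cM_{T_0}\mathbf 1_{v_1>0}+\cM_{T_1}\mathbf 1_{v_1<0}$. Write $\mathfrak a(F):=\int_{v_1>0}v_1F(\ell,v)\dd v$. By Lemma \ref{lem:max} and \eqref{eq:n}, there are $c_0,C_0>0$ such that all these solutions satisfy
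\[
F\le C_0w_{15},\qquad\rho\ge c_0,\qquad\nu_F\ge c_0\jb v,\qquad\mathfrak a(F)\le C_0 .
\]
Choose $K\ge C_0$ so large that these bounds imply $Q^+(F,F)<Kw_{15}\nu_F$, and that $\cM_{T_0}+2C_0\cM_{T_1}\le Kw_{15}$.

Let $\mathcal X$ be the space of symmetric functions in $C([0,\ell];L^1(\R^3))$. For $F\in\mathcal X$, set $\tilde F:=\min\{F_+,Kw_{15}\}$, with density $\tilde\rho$. We have $\nu_{\tilde F}\ge\tilde\rho|v|-CK$. By \eqref{eq:pov2} there is thus $R$ such that $Q^+(\tilde F,\tilde F)\le Kw_{15}\nu_{\tilde F}$ for $|v|\ge R$, whenever $\tilde\rho\ge c_0/2$. Let $\cO\subset\mathcal X$ be defined by
\begin{gather*}
\|F\|_{\mathcal X}<K\|w_{15}\|_{L^1}+1,\qquad\min\tilde\rho>c_0/2,\qquad\mathfrak a(\tilde F)<2C_0,\\
Q^+(\tilde F,\tilde F)<Kw_{15}\nu_{\tilde F}\quad\text{on }[0,\ell]\times\{|v|\le R\}.
\end{gather*}
This set is bounded, it is open by Lemma \ref{lem:sub}, and it contains all the solutions above. For $F\in\overline\cO$, let $U=\mathcal T_\lambda F$ solve
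\[
v_1\partial_yU=\lambda\,\big(Q^+(\tilde F,\tilde F)-\nu_{\tilde F}U\big)/\tilde\rho
\]
with incoming data $\cM_{T_0}$ and $\mathfrak a(\tilde F)\cM_{T_1}$. By comparison, $0\le U\le Kw_{15}$.

By Lemma \ref{lem:sub} and weak-$*$ compactness, $Q^+(\tilde F,\tilde F)$ and $\nu_{\tilde F}$ are locally equicontinuous in $v$, uniformly in $F$ and $y$. The functions $U$ are therefore equicontinuous on compact subsets of $[0,\ell]\times\{v_1\ne0\}$. Hence $(\lambda,F)\mapsto\mathcal T_\lambda F$ is compact with values in $\mathcal X$. It is continuous by the same lemma.

A fixed point of $\mathcal T_\lambda$ satisfies $F=\tilde F$ and solves the equation. Its mass flux vanishes at $y=\ell$, hence also at $y=0$, so both reflection conditions hold. Thus it lies in $\cO$, and not on $\partial\cO$. Finally, at $\lambda=0$, replace $\mathfrak a(\tilde F)$ by $t\,\mathfrak a(\tilde F)+1-t$ with $t\in[0,1]$. This deforms $\mathcal T_0$ into the constant map $F^0$, and $F^0$ is the only fixed point along the way. The Leray--Schauder degree of $\mathrm{Id}-\mathcal T_1$ on $\cO$ is therefore $1$, and a solution exists.
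\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fourier}]
By Theorem \ref{thm:gauss} we may assume that $\varepsilon$ is small. Lemma \ref{lem:max} gives $1/\rho=\theta+O(\varepsilon)$. Inserting \eqref{eq:asym} into \eqref{eq:back}, we find
\[
P=p+O(\varepsilon),\qquad x=\frac{T_0^{3/2}-\theta(y)^{3/2}}{T_0^{3/2}-T_1^{3/2}}+O(\varepsilon).
\]
Thus $\theta(y)=T(x)+O(\varepsilon)$, and $f=P(M_\theta+h)=pM_{T(x)}+O(\varepsilon)$ in $L^\infty_{14}$. The heat flux of $f$ is
\[
Pq=\tfrac23\kappa\big(T_0^{3/2}-T_1^{3/2}\big)\varepsilon+O(\varepsilon^2)=-\varepsilon\kappa\sqrt T\,T'+O(\varepsilon^2).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Let $(\theta,h,q)$ and $(\hat\theta,\hat h,\hat q)$ come from two steady states with the same small $\varepsilon$. By Lemma \ref{lem:max} and \eqref{eq:theta}, the quantities $h$, $\hat h$, $\theta'$, $\hat\theta'$ and $\hat\theta-\theta$ are all $O(\varepsilon)$. Set
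\[
X:=\sup_y\|\hat h-h\|_{14},\qquad Y:=\sup_y|\hat\theta-\theta| .
\]
The difference $\hat h-h$ solves \eqref{eq:lin} with $\alpha=\hat\theta'-\theta'$ and
\[
g=(L_{\hat\theta}-L_\theta)\hat h-\hat\theta'v_1(\dot M_{\hat\theta}-\dot M_\theta)+\Gamma(\hat\theta,\hat h)-\Gamma(\theta,h),
\]
so that $\|g\|_{13}\le C\varepsilon(X+Y)$. At the walls both temperatures equal $T_i+O(\varepsilon)$. By \eqref{eq:hbc}, the incoming part of $\hat h-h$ is then a multiple of $\dot\cM_\theta$ up to $O(\varepsilon Y)$. Lemma \ref{lem:linear} gives
\begin{equation}\label{eq:X}
X\le C|\hat q-q|+C\varepsilon Y .
\end{equation}

The function $\theta\mapsto(T_i-\theta)/\sqrt\theta$ has a strictly negative derivative. So the second formula in \eqref{eq:hbc} gives $|\hat\theta-\theta|\le CX$ at the walls. We now subtract the two identities \eqref{eq:K} and integrate from $0$ to $y\le1/\varepsilon$. The two values of $\mathcal N$ differ by $O(\varepsilon X+\varepsilon^2Y)$, and those of $\Psi_\theta(v_1h)$ by $O(X+\varepsilon Y)$. Hence
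\[
2\kappa\big(\hat\theta(y)^{1/2}-\theta(y)^{1/2}\big)+(\hat q-q)\,y=O(X+\varepsilon Y).
\]
At $y=\ell$ this gives $|\hat q-q|\le C\varepsilon(X+\varepsilon Y)$. For general $y$ it then gives $Y\le C(X+\varepsilon Y)$. With \eqref{eq:X}, we get $X+\varepsilon Y\le C\varepsilon(X+\varepsilon Y)$. For small $\varepsilon$ this forces $\hat F=F$, and the two steady states coincide by \eqref{eq:back}.
\end{proof}

\appendix
\section{Some technical tools on the linearized operator}

In this appendix all functions are symmetric, and $\theta$ ranges over a compact subset of $(0,\infty)$ on which the constants may depend. We use two classical facts \cite{Gra,CIP,Caf}.
\begin{itemize}
\item In $L^2(M_\theta^{-1})$, the null space of $L_\theta$ is spanned by $M_\theta$, $v_1M_\theta$ and $|v|^2M_\theta$. If $\Pi$ is the orthogonal projection onto it, then
\begin{equation}\label{eq:gap}
-\int\frac{hL_\theta h}{M_\theta}\ge c\int\jb v\frac{(h-\Pi h)^2}{M_\theta}.
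\end{equation}
\item If $g$ is bounded, compactly supported and orthogonal to this null space, then $L_\theta h=g$ has a solution for which $h/\sqrt{M_\theta}$ is bounded.
\end{itemize}
We pass between polynomial and Gaussian weights by splitting off the large velocities, as in \cite{Caf,GMM}. Write $L_\theta=\cK_\theta-n_\theta$, where $n_\theta:=\theta\nu_{M_\theta}\ge\max\{|v|,c\}$. Then
\[
|\cK_\theta h|\le\cK_\theta^\sharp|h|,\qquad\text{where }\ \cK_\theta^\sharp h:=\theta\big(2Q^+(M_\theta,h)+M_\theta\nu_h\big).
\]
Let $\Omega(v):=e^{-|v|^2/3\theta}$. For $R$ large enough,
\begin{equation}\label{eq:barrier}
\cK_\theta^\sharp w_{14}\le\tfrac12n_\theta w_{14},\qquad\cK_\theta^\sharp\Omega\le\tfrac12n_\theta\Omega\qquad\text{for }|v|\ge R .
\end{equation}
The first inequality follows from \eqref{eq:pov1} for $M_\theta^<$ and from \eqref{eq:sub} for $M_\theta^>$. For the second, note that $M_\theta(v')\Omega(v_*')\le C\Omega(v)\Omega(v_*)e^{-(v_1')^2/6\theta}$, so that $Q^+(M_\theta,\Omega)\le C\Omega$ by \eqref{eq:arch}.

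\begin{lem}[The heat flux functional]\label{lem:inverse}
There are functionals $\Psi_\theta(g)=\int\psi_\theta g\dd v$, with $\theta\mapsto\psi_\theta\in L^1(w_{13}\dd v)$ smooth, such that
\[
\Psi_\theta(v_1\dot M_\theta)=\frac\kappa{\sqrt\theta},\qquad
\Psi_\theta(L_\theta h)=-\frac12\int v_1|v|^2h\dd v
\]
for all $h\in L^\infty_{14}$ with $\int v_1h=0$.
\end{lem}

\begin{proof}
Let $E_k$ be the subspace of $L^\infty_k$ on which the integrals against $1$, $v_1$ and $|v|^2$ vanish. We first show that $L_\theta:E_{14}\to E_{13}$ is bijective.

Suppose that $L_\theta h=0$, and choose $A$ with $|h|\le A\Omega$ for $|v|\le R$. By \eqref{eq:barrier}, the bound $|h|\le A\Omega+Bw_{14}$ implies the same bound with $B/2$ in place of $B$. Hence $|h|\le A\Omega$, so $h\in L^2(\jb vM_\theta^{-1})$, and $h=0$ by \eqref{eq:gap}.

Given $g\in E_{13}$, we solve $n_\theta h_1=\mathbf 1_{|v|\ge R}\cK_\theta h_1-g$ in $L^\infty_{14}$ by a Neumann series. Then $L_\theta h_1-g=\mathbf 1_{|v|<R}\cK_\theta h_1$ is compactly supported and belongs to $E_{13}$. So it equals $L_\theta h_2$ for some $h_2\in L^\infty_{14}$. Adding an element of the null space to $h_1-h_2$ gives a preimage of $g$ in $E_{14}$.

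The operator $L_\theta$ depends smoothly on $\theta$ in norm, and therefore so does its inverse. On $E_{13}$, set $\Psi_\theta(g):=-\frac12\int v_1|v|^2L_\theta^{-1}g$. Extend it to $L^\infty_{13}$ by composing with a fixed weak-$*$ continuous projection onto $E_{13}$. By Lemma \ref{lem:sub}, $L_\theta$ is sequentially weak-$*$ continuous. By weak-$*$ compactness, so is its inverse. Hence $\Psi_\theta$ is given by a function $\psi_\theta\in L^1(w_{13}\dd v)$.

The first identity is the definition of $\kappa$ when $\theta=1$, and follows in general from the scaling \eqref{eq:scale}. For the second, $h-L_\theta^{-1}L_\theta h$ is a combination of $M_\theta$ and $|v|^2M_\theta$, which carries no heat flux.
\end{proof}

The energy argument in the next proof is the classical one for the Milne problem \cite{BCN}.

\begin{lem}[Linear estimate on long intervals]\label{lem:linear}
For $K>1$ there are $\delta,C>0$ with the following property. Let $I$ be a compact interval of length at least $1/\delta$, and let $\theta:I\to[1/K,K]$ satisfy $|\theta'|\le\delta$. Let $h$ be bounded in $L^\infty_{14}$, and continuous and $C^1$ in $y$ on $\{v_1\ne0\}$. Assume \eqref{eq:constr} and
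\begin{equation}\label{eq:lin}
v_1\partial_yh+\alpha(y)\,v_1\dot M_\theta=L_\theta h+g
\end{equation}
for some continuous function $\alpha$. Assume that at each endpoint the incoming part of $h$ equals $\beta\dot\cM_\theta+g_b$, for some $\beta\in\R$ and $g_b$ depending on the endpoint. Then
\[
\sup_I\|h\|_{14}\le C\Big(\sup_I\Big|\int v_1|v|^2h\dd v\Big|+\sup_I\|g\|_{13}+\max_{\partial I}\|g_b\|_{14}\Big).
\]
\end{lem}

\begin{proof}
If not, there is a sequence with $\delta_m\to0$ and $\sup\|h_m\|_{14}=1$, for which the bracket on the right tends to zero.

\emph{Step 1: a nonzero limit.} The numbers $\beta_m$ are bounded. So are the functions $\alpha_m$, because
\begin{equation}\label{eq:alpha}
\alpha\int|v_1|\dot M_\theta\dd v=\int\sgn(v_1)\,(L_\theta h+g)\dd v .
\end{equation}
After enlarging $R$, \eqref{eq:barrier} and the comparison principle give $|h_m|\le\frac34w_{14}$ for $|v|\ge R$ and large $m$. Hence $|h_m(y_m,v_m)|\ge c$ at some points with $|v_m|\le R$. After translating, reflecting and extracting a subsequence, we may assume that $y_m$ is bounded, and that the intervals either exhaust $\R$, or start at $0$ and exhaust $[0,\infty)$. We may also assume that $\theta_m$ tends locally uniformly to a constant $\theta$ and, in the second case, that $\beta_m\to\beta$ at $y=0$.

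Since $v_1\partial_yh_m$ is bounded, the functions $y\mapsto\int h_m\varphi\dd v$ are equicontinuous for each $\varphi\in L^1$. So a subsequence of $h_m$ converges weakly-$*$ in $v$, locally uniformly in $y$. By Lemma \ref{lem:sub} and \eqref{eq:alpha}, $\cK_{\theta_m}h_m$ and $\alpha_m$ converge locally uniformly. As $n_\theta\ge\max\{|v_1|,c\}$, Duhamel's formula shows that $h_m$ converges uniformly on bounded subsets of $\{v_1\ne0\}$. The limit $h$ is continuous there and is not zero. It satisfies $|h|\le w_{14}$, \eqref{eq:constr}, $\int v_1|v|^2h=0$, and \eqref{eq:lin} with $g=0$ and bounded $\alpha$. On the half-line, $h(0,v)=\beta\dot\cM_\theta(v)$ for $v_1>0$.

\emph{Step 2: the limit vanishes.} Fix $A$ large. By \eqref{eq:barrier} and Duhamel's formula, the bound $|h|\le A\Omega+Bw_{14}$ implies the same bound with $B/2$ in place of $B$. Hence $|h|\le A\Omega$, and the function $\mathcal E(y):=\int v_1h^2/M_\theta$ is bounded.

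Multiply \eqref{eq:lin} by $h/M_\theta$ and integrate in $v$. The term containing $\alpha$ vanishes, because $\dot M_\theta/M_\theta$ is affine in $|v|^2$. The three functionals in \eqref{eq:constr} are independent on the null space of $L_\theta$, so $\Pi h$ is controlled by $h-\Pi h$. Thus \eqref{eq:gap} gives
\[
\mathcal E'\le-c\int\jb v\frac{h^2}{M_\theta}\le-c|\mathcal E| .
\]
Boundedness as $y\to+\infty$ forces $\mathcal E\ge0$. On the whole line, boundedness as $y\to-\infty$ forces $\mathcal E\le0$. On the half-line, $\dot\cM_\theta/M_\theta$ is also affine in $|v|^2$, so
\[
\mathcal E(0)=\int v_1\frac{(h(0,v)-\beta\dot\cM_\theta)^2}{M_\theta}\dd v\le0,
\]
and again $\mathcal E\le0$ because $\mathcal E$ is nonincreasing. In both cases $\mathcal E\equiv0$, and hence $h\equiv0$. This contradicts Step 1.
\end{proof}

\end{document}
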